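\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\oX}{\overline{X}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}

\title{Unbounded quantum advantage and duality gap\\ for compound wiretap channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sender has $N$ parallel links. An unknown set of them, taken from a given family, reaches the receiver, and the others go to an eavesdropper. We construct families for which one use of qubit links transmits a qubit, hence a secret bit, without error or leakage, while the secrecy capacity with bit links is $O(N^{-1/8}\log N)$. The result rests on a classical separation: a compound wiretap channel of secrecy capacity at least one whose dual has secrecy capacity $O(N^{-1/8}\log N)$. Both results extend to perfect secret sharing. There are access structures with quantum schemes of information ratio at most $13$ for which every classical scheme, with secrets of any length, has ratio $\Omega(N^{1/8}/\log N)$. There are also access structures of classical ratio at most $5$ whose duals have ratio $\Omega(N^{1/8}/\log N)$. To our knowledge, only constant factors were known in either comparison.
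\end{abstract}

\section{Introduction}

In a compound wiretap channel one code has to be reliable and secret for a whole family of channels \cite{liang}. Bjelakovi\'c, Boche and Sommerfeld \cite{bbs} determined the secrecy capacity when the transmitter has channel state information (CSI). Without CSI they obtained a multi-letter formula, whose behaviour is poorly understood even for noiseless channels.

The basic noiseless case consists of $N$ parallel binary links, as in \cite{ow}. The state specifies which links reach the receiver and which are seen by the eavesdropper. Coding for this channel is the asymptotic form of secret sharing with a general access structure (cf.\ \cite{zou}).

Linear codes suggest two principles for such channels. The first is \emph{duality}: the rate should not change when every set of links is replaced by its complement and the roles of receiver and eavesdropper are exchanged. This holds for linear codes \cite{jm} and for abelian group codes \cite{jk}. The second is that \emph{qubit links are worth about as much as bit links}. Indeed, a stabiliser code for a family of erasure patterns gives a classical wiretap code of the same rate, in which the message selects a coset of the stabiliser in its normaliser. We show that for the capacity itself both principles fail by a factor polynomial in $N$.

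In Section \ref{sec:dual} we construct a channel with secrecy capacity at least $1$ whose dual has secrecy capacity $O(N^{-1/8}\log N)$. In Section \ref{sec:quantum} we derive from it a family of erasure patterns that can be corrected exactly for one qubit, although the same patterns on bit links leave a secrecy capacity of only $O(N^{-1/8}\log N)$. Section \ref{sec:sharing} transfers both results to perfect secret sharing. Our channel codes use the channel once and have no error and no leakage. The converses cover all block lengths and hold under weak secrecy.

Whether an access structure and its dual have the same information ratio is a long-standing question; see \cite[Conjecture 1]{csdual} and \cite{bogdanov}. The closest earlier results are due to Kaced \cite{kaced}, who showed that the entropy region is not closed under duality, and Csirmaz \cite{csdual}, who deduced a strict inequality for almost perfect schemes on $174$ participants. Our result shows that the ratio of the dual is not bounded by any function of the ratio of the structure.

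For quantum secret sharing \cite{cgl}, Gottesman \cite{gottesman} showed that quantum shares can save a factor of two. Recent work \cite{qcds} uses quantum communication for conditional disclosure of secrets and for forbidden graph structures. For those tasks the classical cost per bit of a long secret is already constant \cite{aa}, so they give no unbounded gap in rate. The best lower bounds on the classical information ratio of any access structure are linear in $N$ \cite{cslarge,williamson}. Hence a gap of more than linear order, in either of our comparisons, would require improving those bounds.

The main new ingredients are the channel and its nonlinear code. The converse combines two known techniques. One is the copy argument of Zhang and Yeung \cite{zy}, iterated as in Mat\'u\v{s}'s infinite series of inequalities \cite{matus} (see also \cite{kr}). The other is the use of the chain rule to find a conditioning under which variables are nearly independent, as in \cite{rt}. The quantum code runs the classical one in superposition, an idea used in \cite{smith,devetak}, and combines this with teleportation \cite{tele}.

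\section{Compound wiretap channels with parallel links}

Logarithms are to base $2$ and all random variables have finite range. Let $P$ be a finite set of links. For $x=(x_i)_{i\in P}$ and $U\subseteq P$ we write $x_U=(x_i)_{i\in U}$.

Two families $\cT,\cV$ of subsets of $P$ define a compound wiretap channel $\fW(\cT,\cV)$ with input alphabet $\{0,1\}^P$ and state set $\cT\times\cV$. In state $(T,V)$ the input $x$ produces $(T,x_T)$ at the receiver and $(V,x_V)$ at the eavesdropper.

An $(n,J_n)$ code consists of a decoder and a stochastic encoder that does not depend on the state. The encoder maps a message in $\{1,\dots,J_n\}$ to strings $X_i\in\{0,1\}^n$, $i\in P$. The state is fixed during the block. We denote the uniformly distributed message by $S$.

\begin{definition}
A rate $R$ is achievable if there are $(n,J_n)$ codes with $\liminf_n \frac1n\log J_n\ge R$ whose error probability, maximised over messages and over $T\in\cT$, tends to zero, and for which
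\begin{equation}\label{eq:secrecy}
\max_{V\in\cV} I(S;X_V)\to 0 .
\end{equation}
The supremum of the achievable rates is the secrecy capacity $C_S(\fW(\cT,\cV))$.
\end{definition}

\emph{Remark.} This is the strong secrecy capacity without CSI of \cite{bbs}. Our upper bounds remain valid for the average error probability and with $o(n)$ leakage in place of (\ref{eq:secrecy}).

Write $\cT^c=\{P\setminus T:T\in\cT\}$. The \emph{dual} of $\fW=\fW(\cT,\cV)$ is
\[
\fW^\perp=\fW(\cV^c,\cT^c).
\]
With CSI at the transmitter, the formula of \cite{bbs} gives the same capacity $\min_{T,V}|T\setminus V|$ for $\fW$ and $\fW^\perp$.

The \emph{erasure channel} of a family $\cT$ is $\fE(\cT)=\fW(\cT,\cT^c)$. Error and leakage are maximised separately, so its capacity is unchanged if only the states $(T,P\setminus T)$ occur. The eavesdropper then obtains exactly the links that the receiver loses. This model also makes sense when each link carries a qubit.

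\begin{definition}
The family $\cT$ \emph{carries a qubit} if there is an isometry $\mathbb{C}^2\to(\mathbb{C}^2)^{\otimes P}$ such that, for every $T\in\cT$, some quantum operation on the qubits in $T$ restores every input state, and the state of the qubits outside $T$ does not depend on the input.
\end{definition}

In this case the compound qubit channel has quantum capacity and secrecy capacity at least $1$.

\section{Capacity results}

\subsection{Preliminaries}

All our converses use the following non-Shannon inequality.

\begin{lemma}\label{lem:ineq}
Let $A,B,C,R,S$ be random variables and put $\delta=I(A,S;B|R)+I(A,S;R|B)$. For every integer $k\ge1$,
\begin{equation}\label{eq:ineq}
H(S|R,C)\le H(S|A,B)+I(B,S;A|C)+k\delta+\frac{H(B)}{k}.
\end{equation}
The same holds with every term conditioned on a further random variable.
\end{lemma}

\begin{IEEEproof}
Put $U=(A,S)$ and $(R_0,B_0)=(R,B)$. For $j\ge1$, using fresh randomness, draw $R_j$ from $P_{R|UB}(\cdot|U,B_{j-1})$ and then $B_j$ from $P_{B|UR}(\cdot|U,R_j)$. This has three consequences:
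\begin{itemize}
\item all triples $(U,R_j,B_j)$ and $(U,R_{j+1},B_j)$ have the law of $(U,R,B)$;
\item given $U$, the sequence $R_0,B_0,R_1,B_1,\dots$ is a Markov chain whose law is invariant under $j\mapsto j+1$;
\item the new variables are independent of $(R,C)$ given $(U,B)$.
\end{itemize}
For consecutive terms $Z_0,\dots,Z_r$ of the sequence,
\[
I(U;Z_1,\dots,Z_r|Z_0)\le\sum_{i=1}^r\big(H(Z_i|Z_{i-1})-H(Z_i|U,Z_{i-1})\big)=\sum_{i=1}^r I(U;Z_i|Z_{i-1}).
\]
Hence for every $j\ge 0$
\begin{equation}\label{eq:drift}
I(U;B_j|B)\le j\delta,\qquad I(U;B_j|R)\le (j+1)\delta .
\end{equation}
We start from
\begin{equation}\label{eq:split}
H(S|R,C)\le H(S|C,B_j)+I(S;B_j|R,C)\le H(S|A,B_j)+I(S;A|C,B_j)+I(S;B_j|R,C).
\end{equation}
The first term on the right equals $H(S|A,B)$. For the second, $I(B_j;C|U,B)=0$ and (\ref{eq:drift}) give
\begin{align*}
I(S;A|C,B_j)&\le I(B,S;A|C)+I(B_j;A|B,S,C)\\
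&\le I(B,S;A|C)+I(B_j;U,C|B)\le I(B,S;A|C)+j\delta .
\end{align*}
For the third, put $f_j=I(B_0;B_j|U)$. Then
\[
I(S;B_j|R,C)\le I(U,B,C;B_j|R)=I(U;B_j|R)+f_j-I(R_0;B_j|U).
\]
By shift invariance and data processing, $I(R_0;B_j|U)=I(R_1;B_{j+1}|U)\ge f_{j+1}$. Thus (\ref{eq:split}) yields
\[
H(S|R,C)\le H(S|A,B)+I(B,S;A|C)+(2j+1)\delta+f_j-f_{j+1}.
\]
Averaging over $j=0,\dots,k-1$ and using $f_0-f_k\le H(B)$ proves (\ref{eq:ineq}). For the conditional version, apply (\ref{eq:ineq}) at each value of the conditioning variable and average.
\end{IEEEproof}

We also need the standard criterion for correcting a quantum erasure.

\begin{lemma}\label{lem:erasure}
Let $E$ be an isometry from a finite-dimensional Hilbert space into $\mathcal{H}_1\otimes\mathcal{H}_2$. If the reduced state of $E\ket\phi$ on $\mathcal{H}_2$ is the same for all unit vectors $\ket\phi$, then a quantum operation on $\mathcal{H}_1$ restores every input state.
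\end{lemma}

\begin{IEEEproof}
See \cite{kl} and \cite{cgl}.
\end{IEEEproof}

\subsection{A channel and its dual}\label{sec:dual}

For the rest of the paper $m\ge4$ is a power of two, and
\[
\varepsilon_m=\frac{3\log m+11}{m-3}.
\]
Put $D=m^3$ and fix $M\subseteq\ff_D$ with $|M|=m$. The \emph{points} are the elements of $M\times\ff_D$. The \emph{lines} are the sets $\{(u,\alpha u+\beta):u\in M\}$ with $\alpha,\beta\in\ff_D$. A \emph{flag} is a pair $(a,b)$ of a point $a$ and a line $b\ni a$. Each line has $m$ points, each point is on $D$ lines, and two lines share at most one point. There are $m^4$ points, $m^6$ lines and $m^7$ flags.

The set $P$ of links is the disjoint union of the following \emph{blocks}:
\begin{itemize}
\item a block $\cA_a$ of $m+1$ links for each point $a$;
\item a block $\cB_b$ of $\ell=\log m+2$ links for each line $b$;
\item a block $\cQ_{ab}$ of $2(m+1)$ links for each flag $(a,b)$.
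\end{itemize}
Thus $N=|P|$ lies between $2m^8$ and $3m^8$, and $\varepsilon_m=O(N^{-1/8}\log N)$.

The family $\cT$ consists of the sets
\[
T_{ab}=\cA_a\cup\cB_b\cup\cQ_{ab},
\]
one for each flag. The family $\cV$ contains, for each point $a$ and each set $J$ of lines through $a$, the set
\begin{equation}\label{eq:V}
V_{a,J}=\bigcup_{b\ni a}\cQ_{ab}\ \cup\ \bigcup_{b\in J}\cB_b\ \cup\bigcup_{b\ni a,\ b\notin J}\ \bigcup_{c\in b\setminus\{a\}}(\cA_c\cup\cQ_{cb}).
\end{equation}
So the eavesdropper sees all flags at $a$. On each line through $a$ she sees in addition either the block of the line, or all other points of the line together with their flags on it.

\begin{theorem}\label{thm:dual}
The channel $\fW=\fW(\cT,\cV)$ satisfies
\[
C_S(\fW)\ge1,\qquad C_S(\fW^\perp)\le\varepsilon_m .
\]
Rate $1$ is attained on $\fW$ by a code of block length one with no error and no leakage.
\end{theorem}

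The two halves of the theorem are contained in the next two lemmata. The converse allows arbitrary classical side information, which we will need later.

\begin{lemma}\label{lem:code}
There is a stochastic encoder $p(x|s)$, $s\in\{0,1\}$, $x\in\{0,1\}^P$, such that $x_T$ determines $s$ for every $T\in\cT$, and the law of $x_V$ does not depend on $s$ for any $V\in\cV$.
\end{lemma}

\begin{IEEEproof}
Let $\ff$ be the field with $2^{m+1}$ elements, and identify its additive group with $\ff_2^{m+1}$. Write $e_1,\dots,e_{m+1}$ for the unit vectors and $y[j]$ for the $j$-th coordinate of $y$. The encoder makes the following independent uniform choices:
\begin{itemize}
\item for each point $a$, elements $k_a\in\ff$ and $d_a\in\ff\setminus\{0\}$;
\item for each line $b$, an element $\gamma_b\in\ff$ and a bijection $\pi_b:b\cup\{*\}\to\{1,\dots,m+1\}$.
\end{itemize}
Call $j_b=\pi_b(*)$ the pointer of $b$. For each flag put
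\[
y_{ab}=\gamma_b+e_{\pi_b(a)},\qquad \Delta_{ab}=e_{\pi_b(a)}+e_{j_b}\ne0,\qquad
\mu_{ab}=\Delta_{ab}/d_a,\qquad \nu_{ab}=y_{ab}+\mu_{ab}k_a .
\]
The encoder sends
\[
k_a\ \text{ on }\cA_a,\qquad (j_b,\ s+\gamma_b[j_b])\ \text{ on }\cB_b,\qquad (\mu_{ab},\nu_{ab})\ \text{ on }\cQ_{ab}.
\]
A receiver holding $T_{ab}$ computes $y_{ab}=\nu_{ab}+\mu_{ab}k_a$. Since $\pi_b(a)\ne j_b$, we have $y_{ab}[j_b]=\gamma_b[j_b]$, and this gives $s$.

For secrecy fix $V_{a,J}$. Transform the random choices as follows, leaving all others as they are.
\begin{enumerate}
\item Replace $k_a$ by $k_a+d_a$.
\item For $b\in J$, replace $\gamma_b$ by $\gamma_b+\Delta_{ab}$.
\item For $b\ni a$ with $b\notin J$, exchange the values $\pi_b(a)$ and $\pi_b(*)$. For each $c\in b\setminus\{a\}$, replace $d_c$ by $d_c\Delta'_{cb}/\Delta_{cb}$, where $\Delta'_{cb}$ is the value of $\Delta_{cb}$ after the exchange.
\end{enumerate}
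Step 3 is well defined because a point $c\neq a$ lies on at most one line through $a$. The transformation is an involution, so it preserves the uniform distribution. We check that applying it while flipping $s$ leaves $x_{V_{a,J}}$ unchanged.

For every $b\ni a$, the values $\Delta_{ab}$ and $\mu_{ab}$ are unchanged. Step 2 or step 3 adds $\Delta_{ab}$ to $y_{ab}$, and step 1 adds $\mu_{ab}d_a=\Delta_{ab}$ to $\mu_{ab}k_a$. Hence $\nu_{ab}$ is unchanged.

For $b\in J$, the pointer is unchanged, and both $s$ and $\gamma_b[j_b]$ are flipped. Hence the content of $\cB_b$ is unchanged.

For $b\ni a$ with $b\notin J$ and $c\in b\setminus\{a\}$, the values $k_c$ and $y_{cb}$ are unchanged, and the new $d_c$ keeps $\mu_{cb}$ fixed. Hence $\nu_{cb}$ is unchanged too. This covers all blocks in (\ref{eq:V}).
\end{IEEEproof}

\begin{lemma}\label{lem:converse}
Let $S$, $G$ and $X_i$, $i\in P$, be random variables with $H(X_i)\le h$ for all $i$. Then there are $T\in\cT$ and $V\in\cV$ such that
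\begin{equation}\label{eq:converse}
H(S|X_{P\setminus T},G)\le H(S|X_{P\setminus V},G)+\frac{(3\log m+11)h+3H(S)}{m}.
\end{equation}
\end{lemma}

\begin{IEEEproof}
For $U\subseteq P$ write $\oX(U)=(X_{P\setminus U},G)$ for what is known when the links in $U$ are hidden. Let $A_a$, $B_b$ and $Q_{ab}$ be the restrictions of $X$ to $\cA_a$, $\cB_b$ and $\cQ_{ab}$. Then
\[
H(A_a,S)\le h_A:=(m+1)h+H(S),\qquad H(B_b,S)\le h_B:=\ell h+H(S).
\]
Order the points of each line arbitrarily. For a flag $(a,b)$, let $\cR_{ab}$ be the union of the sets $\cA_c\cup\cQ_{cb}$ over the points $c$ that precede $a$ on $b$. We look for a flag at which all mutual informations in Lemma \ref{lem:ineq} are small.

\emph{Selection along a line.} Fix $b$. For $a\in b$ put
\[
\varphi_{ab}=I\big(B_b,S;A_a,Q_{ab}\,\big|\,\oX(T_{ab}\cup\cR_{ab})\big)
=H\big(B_b,S\big|\oX(\cB_b\cup\cR_{ab}\cup\cA_a\cup\cQ_{ab})\big)-H\big(B_b,S\big|\oX(\cB_b\cup\cR_{ab})\big).
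\]
These numbers are non-negative. Their sum over $a\in b$ telescopes and is at most $h_B$. Therefore more than half of the flags on each line satisfy
\begin{equation}\label{eq:line}
\varphi_{ab}\le 2h_B/m .
\end{equation}

\emph{Selection at a point.} Fix $a$. Each line $b\ni a$ has two \emph{pieces}: the first is $\cB_b\cup\cQ_{ab}$ and the second is $\cR_{ab}\cup\cQ_{ab}$. Pieces of different lines through $a$ are disjoint, and no piece meets $\cA_a$. Start with $\cC_a=\emptyset$ and with all lines through $a$ unused. As long as some unused line has a piece $Z$ with
\begin{equation}\label{eq:greedy}
I\big(A_a,S;X_Z\,\big|\,\oX(\cA_a\cup\cC_a\cup Z)\big)>2h_A/D,
\end{equation}
add one such piece to $\cC_a$ and declare its line used at $a$. Each step increases $H(A_a,S|\oX(\cA_a\cup\cC_a))$ by the left side of (\ref{eq:greedy}). This entropy stays in $[0,h_A]$, so fewer than $D/2$ lines are used. From now on $\cC_a$ denotes the final set.

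\emph{Combining the selections.} Each selection discards fewer than half of all flags. So there is a flag $(a,b)$ that satisfies (\ref{eq:line}) and for which $b$ is unused at $a$. The five sets $\cA_a$, $\cB_b$, $\cQ_{ab}$, $\cR_{ab}$, $\cC_a$ are disjoint. Let $A,B,Q,R,C$ be the restrictions of $X$ to them, in this order, and let $O$ consist of $G$ and all remaining $X_i$. By (\ref{eq:line}), and because (\ref{eq:greedy}) fails for both pieces of $b$,
\[
I(B,S;A,Q|C,O)\le\frac{2h_B}{m},\qquad
I(A,S;B,Q|R,O)\le\frac{2h_A}{D},\qquad
I(A,S;R,Q|B,O)\le\frac{2h_A}{D}.
\]
Dropping $Q$ does not increase these quantities. Lemma \ref{lem:ineq}, conditioned on $O$ and with $k=m$, now gives
\begin{align*}
H(S|R,C,O)&\le H(S|A,B,O)+\frac{2h_B}{m}+\frac{4h_A}{m^2}+\frac{\ell h}{m}\\
&\le H(S|A,B,O)+\frac{(3\ell+5)h+3H(S)}{m},
\end{align*}
where we used $m\ge4$. Note that $3\ell+5=3\log m+11$.

It remains to identify the two conditional entropies. We have $(R,C,O)=\oX(T_{ab})$ and $(A,B,O)=\oX(\cQ_{ab}\cup\cR_{ab}\cup\cC_a)$. Let $J$ be the set of lines whose first piece was added to $\cC_a$. Then $b\notin J$, and $\cQ_{ab}\cup\cR_{ab}\cup\cC_a\subseteq V_{a,J}$. Hence $H(S|A,B,O)\le H(S|\oX(V_{a,J}))$, which proves (\ref{eq:converse}) with $T=T_{ab}$ and $V=V_{a,J}$.
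\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:dual}]
Independent uses of the code of Lemma \ref{lem:code} give $C_S(\fW)\ge1$.

For a sequence of reliable and secret codes for $\fW^\perp$, apply Lemma \ref{lem:converse} with $h=n$ and constant $G$. The sets $P\setminus T$ now belong to the eavesdropper, so the left side of (\ref{eq:converse}) is at least $\log J_n-o(n)$. The sets $P\setminus V$ belong to the receiver, so Fano's inequality bounds the first term on the right by $1+o(1)\log J_n$. Therefore
\begin{equation}\label{eq:rate}
\Big(1-\frac3m-o(1)\Big)\log J_n\le\frac{3\log m+11}{m}\,h+o(n),
\end{equation}
and the rate is at most $\varepsilon_m$.
\end{IEEEproof}

\subsection{Quantum links}\label{sec:quantum}

The code of Lemma \ref{lem:code} has no classical dual of comparable rate. With qubits, however, a dual code can be obtained by running it in superposition.

\begin{theorem}\label{thm:quantum}
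There is an explicit family $\widehat\cT$ of subsets of a set of $4N+1$ links that carries a qubit and satisfies
\[
C_S(\fE(\widehat\cT))\le2\varepsilon_m=O(N^{-1/8}\log N).
\]
\end{theorem}

\begin{IEEEproof}
The set of links $\widehat P$ consists of four copies $P_1,P_1',P_2,P_2'$ of $P$ and one further link $o$. For $U\subseteq P$, let $\widehat U$ consist of $o$ and the copies of $U$ in $P_1$ and $P_2$; we use this notation only for $U\in\cT\cup\cV$. Put
\[
\widehat\cT=\{\widehat T:T\in\cT\}\cup\{\widehat P\setminus\widehat V:V\in\cV\}.
\]

With $p$ from Lemma \ref{lem:code}, define states on $2N$ qubits by
\begin{equation}\label{eq:psi}
\ket{\psi_s}=\sum_x\sqrt{p(x|s)}\,\ket{x}\ket{x}.
\end{equation}
They are orthonormal because $x$ determines $s$. Let $\sigma_{uv}=\sigma_x^u\sigma_z^v$, $u,v\in\{0,1\}$, be the Pauli operators. The encoding isometry is
\[
\ket\phi\longmapsto\frac12\sum_{u,v}\ket{\psi_u}_{P_1P_1'}\,\ket{\psi_v}_{P_2P_2'}\,\big(\sigma_{uv}\ket\phi\big)_o .
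\]

Suppose first that the receiver holds $\widehat T$. Measuring the two copies of $T$ in the standard basis reveals $u$ and $v$, and applying $\sigma_{uv}^{\dagger}$ to $o$ restores $\ket\phi$. The four terms of the sum have orthogonal supports on the copies of $T$. Tracing out $\widehat T$ therefore removes all cross terms and leaves a state that does not depend on $\phi$.

Suppose next that the receiver holds $\widehat P\setminus\widehat V$. This set contains $P_1'$ and $P_2'$, so the state on $\widehat V$ is
\[
\frac14\sum_{u,v}\omega_u\otimes\omega_v\otimes\sigma_{uv}\ket\phi\bra\phi\sigma_{uv}^\dagger,
\qquad\text{where }\ \omega_s=\sum_x p(x|s)\ket{x_V}\bra{x_V}.
\]
By Lemma \ref{lem:code}, $\omega_0=\omega_1$. The state is thus $\omega_0\otimes\omega_0\otimes\frac12 I$ for every $\phi$, and Lemma \ref{lem:erasure} supplies a decoder. Hence $\widehat\cT$ carries a qubit.

Now take a classical code of block length $n$ for $\fE(\widehat\cT)$. For $i\in P$ let $X_i$ be the pair of strings on the copies of $i$ in $P_1$ and $P_2$. Let $G$ be the strings on $P_1'\cup P_2'$. When the receiver holds $\widehat T$, the eavesdropper sees $(X_{P\setminus T},G)$. When the receiver holds $\widehat P\setminus\widehat V$, he sees $(X_{P\setminus V},G)$. Lemma \ref{lem:converse} therefore gives (\ref{eq:rate}) with $h=2n$, and the rate is at most $2\varepsilon_m$.
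\end{IEEEproof}

\emph{Remark.} The proof of Lemma \ref{lem:ineq} fixes a value of the side information and then makes conditional copies. These operations are not available for quantum systems, which is why the converse does not apply to the quantum code.

\subsection{Perfect secret sharing}\label{sec:sharing}

So far only the sets in $\cT$ and $\cV$ were constrained. We now prove the same separations in the standard model, where every set must learn either everything or nothing.

An \emph{access structure} on $P$ is an upward closed family $\Gamma$ of subsets of $P$. Its dual is $\Gamma^\perp=\{U:P\setminus U\notin\Gamma\}$. A \emph{perfect scheme} for $\Gamma$ consists of a secret $S$ with $H(S)>0$ and shares $X_i$, such that $X_U$ determines $S$ for $U\in\Gamma$ and is independent of $S$ otherwise. The \emph{information ratio} $\sigma(\Gamma)$ is the infimum of $\max_iH(X_i)/H(S)$ over all perfect schemes. In a \emph{perfect quantum scheme} a quantum operation encodes a quantum secret into shares. Sets in $\Gamma$ can restore the secret exactly, and the state of any other set does not depend on it.

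\begin{theorem}\label{thm:sharing}
Let $w=4\log m+1$. There are explicit access structures $\Gamma$ on $N$ participants and $\Lambda$ on $2N$ participants with the following properties.
\begin{enumerate}
\item $\Gamma$ has a perfect scheme for a secret of $w$ bits with shares of at most $5w$ bits, while $\sigma(\Gamma^\perp)\ge1/\varepsilon_m$.
\item $\Lambda$ has a perfect quantum scheme for a secret of $w$ qubits with shares of at most $13w$ qubits, while $\sigma(\Lambda)\ge1/\varepsilon_m$.
\end{enumerate}
Here $1/\varepsilon_m=\Omega(N^{1/8}/\log N)$.
\end{theorem}

\begin{IEEEproof}
For $U\subseteq P$, let $\mathcal{G}(U)$ be the bipartite graph on the points and lines that has an edge $ab$ whenever $U$ meets $\cQ_{ab}$. Call a vertex \emph{crowded} if its degree is at least two. Let $U\in\Gamma$ if at least one of the following holds:
\begin{itemize}
\item[(i)] $U$ contains some $T_{ab}$;
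\item[(ii)] $U$ meets $\cA_a$ for a crowded point $a$;
\item[(iii)] $U$ meets $\cB_b$ for a crowded line $b$;
\item[(iv)] there are two crowded points.
\end{itemize}
Each condition is preserved when $U$ grows. With a disjoint copy $P'$ of $P$, put $\Lambda=\{U\cup P':U\in\Gamma^\perp\}$.

\emph{Lower bounds.} Clearly $\cT\subseteq\Gamma$. In $\mathcal{G}(V_{a,J})$ the only crowded point is $a$, and the crowded lines are the lines through $a$ outside $J$. The set $V_{a,J}$ misses the blocks of all these vertices, and every edge has one of them as an endpoint. Hence $V_{a,J}\notin\Gamma$. It follows that $P\setminus T\notin\Gamma^\perp$ for $T\in\cT$ and $P\setminus V\in\Gamma^\perp$ for $V\in\cV$.

Apply Lemma \ref{lem:converse} with $h$ the largest entropy of a share. For a perfect scheme for $\Gamma^\perp$ take $G$ constant, and for one for $\Lambda$ take $G=X_{P'}$. In both cases (\ref{eq:converse}) becomes $H(S)\le\varepsilon_m h$.

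\emph{A scheme for condition (i).} We modify the code of Lemma \ref{lem:code}. Each participant $i$ also receives an independent uniform bit $\tau_i$, and $\nu_{ab}$ is replaced by
\[
\nu_{ab}+\Big(\sum_{i\in T_{ab}}\tau_i\Big)\mathbf{1},
\]
where $\mathbf{1}$ is the all-ones vector. Shares now have two bits, and every $T_{ab}$ still recovers $s$.

Let $U\notin\Gamma$. Every member of $U$ lies in the block of a vertex or an edge of $\mathcal{G}(U)$, so the connected components partition $U$. Given $s$, the shares in different parts depend on disjoint sets of random choices. It therefore suffices to show that the law of each part does not depend on $s$.

Suppose that a component contains a crowded point $a$. Since (iv) fails, it consists of $a$, some lines through $a$, and points of degree one on these lines. Since (ii) fails, $U$ misses $\cA_a$. Let $J$ be the set of lines of the component whose block meets $U$. Since (iii) fails, these lines have no neighbour other than $a$. So this part of $U$ is contained in $V_{a,J}$. Its shares are a function of the unmodified $x_{V_{a,J}}$ and the independent bits $\tau_i$, and Lemma \ref{lem:code} applies.

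Any other component is an isolated point, or a single line $b$ whose neighbours have degree one. Its shares involve $s$ only if $U$ meets $\cB_b$, and then $b$ has degree at most one. In that case replace $\gamma_b$ by $\gamma_b+\mathbf{1}$. If $b$ has a neighbour $a$, also flip $\tau_i$ for one $i\in T_{ab}\setminus U$, which exists because (i) fails. This bijection of the random choices compensates for flipping $s$. Thus $U$ learns nothing.

\emph{The scheme for $\Gamma$.} Each of (ii), (iii) and (iv) is a formula of AND, OR and ``at least two'' gates in which every participant appears at most once. The threshold gates have at most $m^4<2^w$ inputs. Composing Shamir's scheme \cite{shamir} over $\ff_{2^w}$ with the usual schemes for AND and OR \cite{bl} realises each of the three conditions perfectly, with shares of at most $w$ bits.

Share the secret independently with these three schemes, and share each of its $w$ bits with the scheme for (i). Every set in $\Gamma$ recovers the secret, and any other set learns nothing. The shares have at most $5w$ bits.

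\emph{The quantum scheme for $\Lambda$.} Let $p(x|s)$, $s\in\ff_2^w$, now denote the scheme for $\Gamma$. Define $\ket{\psi_s}$ by (\ref{eq:psi}), with the first copy of $x$ distributed to $P$ and the second to $P'$. For $z\in\ff_2^w$ put
\[
\ket{\chi_z}=2^{-w/2}\sum_s(-1)^{z\cdot s}\ket{\psi_s}.
\]
If $U\in\Gamma^\perp$, then $P\setminus U\notin\Gamma$. All unit vectors in the span of the $\ket{\psi_s}$ then have the same reduced state on $P\setminus U$. By Lemma \ref{lem:erasure}, $U\cup P'$ can determine $z$. If $U\notin\Gamma^\perp$, then $x_{P\setminus U}$ determines $s$. Tracing out $P\setminus U$ then removes every term $\ket{\psi_s}\bra{\psi_{s'}}$ with $s\ne s'$, so the state of $U\cup P'$ does not depend on $z$.

To share a classical string $z_0\in\ff_2^w$, choose $z$ uniformly, distribute $\ket{\chi_z}$, and give the members of $P'$ uniformly random strings with sum $z_0+z$. A set that misses a member of $P'$ learns nothing about $z_0$, and the preceding paragraph covers all other sets. This realises $\Lambda$ perfectly with at most $6w$ qubits per share.

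Finally, as in \cite{nmi}, encrypt a secret of $w$ qubits with a uniformly random Pauli operator. Share its $2w$-bit description as above, and give the encrypted state to a fixed member of $P'$. Sets in $\Lambda$ decrypt it. For any other set the shares of the description are independent of its value, so the encrypted state is maximally mixed and uncorrelated with them. No share exceeds $13w$ qubits.
\end{IEEEproof}

\emph{Remark.} The best lower bound on the information ratio that follows from Shannon's inequalities is the same for a structure and its dual (see \cite{csdual}). For $\Gamma^\perp$ it is therefore at most $5$, so a non-Shannon inequality is needed in the converse.

\emph{Remark.} The separations are asymptotic. We have not optimised the constants or the exponent $1/8$, and $\varepsilon_m<1$ requires $m\ge32$. Whether either gap can reach $N^{1-o(1)}$ remains open.

\end{document}
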